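\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F_p}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\mathbf d}
\newcommand{\Rric}{\mathcal R^{{\rm Ric}>0}}
\newcommand{\Rpsc}{\mathcal R^{\rm psc}}
\newcommand{\Rinv}{\mathcal R^{\rm inv}}
\newcommand{\rest}{\,\llcorner\,}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Dirac operators and Ricci curvature in families]
{Invertible Dirac operators and an obstruction to non-negative Ricci
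curvature in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every even dimension $n\geq4$ we construct a bundle of closed simply
connected spin $n$-manifolds which has a fibrewise metric with invertible
Dirac operator, but none of non-negative Ricci curvature. If $4$ divides
$n$, the fibre itself admits positive Ricci curvature. The obstruction is a
sum over the fixed points of a finite group action, weighted by Legendre
symbols. As an application we find simply connected non-spin manifolds of
every dimension $4k$ whose space of Ricci positive metrics is non-empty and
not contractible.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

On a closed spin manifold $M$ the Lichnerowicz formula gives inclusions
\begin{equation}\label{inclusions}
\Rric(M)\subset\Rpsc(M)\subset\Rinv(M)
\end{equation}
between the spaces of metrics with positive Ricci curvature, positive scalar
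curvature and invertible Dirac operator. A basic question is whether index
theory accounts for all of the topology of these spaces when $M$ is simply
connected and $\dim M\geq5$. The last two spaces are then non-empty exactly
when the index vanishes \cite{GL,St,ADH}, and no further obstruction is known
for the first. For concordance classes the expected answers are the
conjectures in \cite[Conjecture~5.7]{RS} and, for $\Rinv$, in the work of
Dahl and Gro\ss e \cite[Section~5]{DG}.

Many non-trivial homotopy classes have been found in these spaces, see for
example \cite{Hi,KS,BER,CSS,KKR}. To our knowledge, all those known on simply
connected manifolds of dimension at least five are detected by Dirac
operators. The classes of Ruberman \cite{Ru} are special to dimension four,
and the non-spin examples of Frenck and Hertl \cite{FH} come from the
fundamental group. The classes in \cite{BWW} live in moduli spaces and come
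from the diffeomorphism group.

We show here that index theory does not give the whole answer for Ricci
curvature. Call a metric on an $n$-manifold \emph{$v$-collapsed} if
$\Ric\geq-(n-1)$ and every unit ball has volume at most $v$. A compact family
of metrics with $\Ric\geq0$ becomes $v$-collapsed after rescaling. So does a
family with $\Ric\cdot\operatorname{diam}^2\geq-\varepsilon(n,v)$.

\begin{thm}\label{main}
For every even $n\geq4$ there are $v>0$, a closed simply connected spin
$n$-manifold $M$ admitting positive scalar curvature, and a smooth bundle
with fibre $M$ over a closed manifold, with the following properties.
\begin{enumerate}
\item The bundle has a fibrewise metric with invertible Dirac operator.
\item It has no fibrewise $v$-collapsed metric. In particular it has no
fibrewise metric of non-negative Ricci curvature.
\end{enumerate}
If $4$ divides $n$, then $M$ is a product of connected sums of copies of
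$S^2\times S^2$ and admits positive Ricci curvature.
\end{thm}

The obstruction is defined as follows. Let $n=2m$, let $p$ be an odd prime,
and let $A=(\Z/p)^m$, with character group $\widehat A=\F^m$. The
\emph{level} of a non-zero character is the position of its last non-zero
coordinate. A tuple $\alpha=(\alpha_1,\dots,\alpha_m)$ is \emph{triangular}
if $\alpha_i$ has level $i$ for all $i$. With the Legendre symbol we define
the homomorphism
\[
\psi:\F^\times\to\F^\times,\qquad \psi(t)=\Big(\frac tp\Big)\,t^{-1}.
\]
Suppose that $A$ acts on a closed oriented $n$-manifold $M$ with finite fixed
set $M^A$. For $x\in M^A$ write
$T_xM\cong\C_{\alpha_1}\oplus\dots\oplus\C_{\alpha_m}$ as oriented
representations. The weights $\alpha_i$ are unique up to order and an even
number of sign changes. Put $\lambda_x=\psi(\det\alpha)$ if they can be
ordered into a triangular tuple $\alpha$, and $\lambda_x=0$ otherwise. Set
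\[
\lambda(M)=\sum_{x\in M^A}\lambda_x\in\F .
\]
For a free $A$-space $S$ let $M_S$ denote the bundle $(S\times M)/A\to S/A$.

\begin{thm}\label{obstruction}
For $n=2m\geq4$ there are $v>0$ and an integer $N$ with the following
property. Let $p\equiv1 \bmod 8N!$ be prime, and let $S=(S^{2k+1})^m$ with
the standard free action of $A$, where $k\geq k_0(n,p)$. If $M$ is a closed
connected oriented $A$-manifold of dimension $n$ with finite fixed set and
$\lambda(M)\neq0$, then $M_S$ has no fibrewise $v$-collapsed metric.
\end{thm}

The metrics in such a family need not have any isometries, so arguments
about isometric actions do not apply directly. We recover the symmetry from
the Segal conjecture, in the form proved by Carlsson \cite{Ca} and by May,
Snaith and Zelewski \cite{MSZ}.

In Section~\ref{sec_examples} we construct actions with $\lambda\neq0$ and
deduce Theorem~\ref{main}. Section~\ref{sec_spaces} contains the following
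application.

\begin{thm}\label{spaces}
For every $k\geq1$ there is a prime $p$ such that each of the following holds
for infinitely many $l$.
\begin{enumerate}
\item For $M=(\#^l\,S^2\times S^2)^k$ the space $\Rric(M)$ is non-empty, and
its inclusion into $\Rinv(M)$ is not an isomorphism on $\F$-homology.
\item For the non-spin manifold $M=(\#^l(\C P^2\#\overline{\C P^2}))^k$ the
space $\Rric(M)$ is non-empty and has non-zero reduced $\F$-homology.
\end{enumerate}
\end{thm}

Thus at least one of the inclusions \eqref{inclusions} is not a weak
equivalence. We do not determine which one. The corresponding question for
scalar curvature is left open, see Conjecture~\ref{conj}.

Several ideas in the proof have earlier sources. Theorem~\ref{obstruction} is
a relative of Gromov's isolation theorem \cite{Gr}, where collapse is
obstructed by the fundamental group. We use scanning as in \cite{GMTW}, and
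the discrete families of cycles of Almgren \cite{Al}. Without the Legendre
symbol the sum $\lambda$ vanishes for effective actions, by a relation of
Conner--Floyd type \cite{CF}. The determinant of the weights was used as a
birational invariant by Reichstein and Youssin \cite{RY}.

\section{Preliminaries}

\subsection{Notation}

Euclidean spaces and representations are finite-dimensional. The open ball of
radius $r$ about the origin is $B(r)$, and $S^W$ is the one-point
compactification of $W$. Families of metrics are continuous in the
$C^\infty$-topology. A fibrewise metric on $M_S$ is the same as a family
$(g_s)_{s\in S}$ with $g_{as}=a_*g_s$ for $a\in A$.

\subsection{Currents}\label{currents}

Rectifiable currents have integer multiplicities and locally finite mass. A
\emph{cycle in} an open set has no boundary in that set. We use slicing
\cite[4.3]{Fe} and the following facts.

\begin{itemize}
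\item[(C1)] A sequence of rectifiable cycles of bounded mass subconverges
weakly to a rectifiable cycle. For rectifiable currents supported in a fixed
compact set, with bounded mass and boundary mass, weak convergence implies
convergence in the integral flat norm \cite[4.2.17]{Fe}.
\item[(C2)] A locally normal $j$-current concentrated on a set of
$j$-dimensional Hausdorff measure zero vanishes \cite[4.1.21]{Fe}.
\item[(C3)] We also use flat chains with coefficients in $\F$ \cite{Fl,Wh},
where every non-zero coefficient has norm one. Homomorphisms $\Z\to\F$ then
increase neither the mass nor the flat norm $\mathcal F$. In the round sphere
$S^k$, a cycle $Z$ of dimension $0<j<k$ with $\mathcal F(Z)\leq c$ bounds a
chain of mass at most $C\mathcal F(Z)$. The constants come from the
deformation theorem and depend on $k$ but not on $p$. A $k$-cycle is a
multiple of $[S^k]$.
\end{itemize}

For currents of finite mass in $B(1)\subset W$ let $\dd(Z,Z')$ be the supremum
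of $|Z(\omega)-Z'(\omega)|$ over all $1$-Lipschitz forms $\omega$ vanishing
outside $B(1)$. On currents of bounded mass lying in a subspace $U$ this
metrizes weak convergence. It changes at most by a universal factor if it is
computed in $U$ instead of $W$.

\subsection{The Segal conjecture}\label{segal}

We use orthogonal spectra as in \cite{Sch}. An orthogonal spectrum $X$ has
equivariant homotopy groups, with
$\pi_0^A(X)=\operatorname{colim}_W[S^W,X(W)]^A$. Restricting a map to fixed
points defines a homomorphism
\[
\Phi:\pi_0^A(X)\longrightarrow
\operatorname{colim}_W\widetilde H_{\dim W^A}\big(X(W)^A;\F\big).
\]
Let $h_A^*$ be the $A$-equivariant cohomology theory represented by the
cofibre $X/p$ of multiplication by $p$.

Let $\mathbf L(V,W)$ be the space of linear isometric embeddings, and let
$\mathbf O(V,W)$ be the Thom space of the bundle of orthogonal complements
over it. We call $X$ \emph{finite of level $K$} if it has a filtration
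$*=X_{-1}\subset X_0\subset\dots\subset X_K=X$ with two properties. At every
representation of $A$ the inclusions are $A$-cofibrations. For each $j$ there
are a finite based $O(j)$-CW complex $B_j$ and a map of spectra
\[
\mathbf O(\R^j,-)\wedge_{O(j)}B_j\longrightarrow X_j/X_{j-1}
\]
which is levelwise an equivariant homotopy equivalence.

\begin{prop}\label{finite}
Let $X$ be finite of level $K$.
\begin{enumerate}
\item For all subgroups $A'\subset A$ the groups $\pi_j^{A'}(X)$ are finitely
generated, and they vanish for $j\ll0$.
\item The map $h_A^*({\rm pt})\to h_A^*(EA)$ is an isomorphism.
\item If $d=\dim W^A\geq2K+1$, then stabilization
\[
\widetilde H_d(X(W)^A;\F)\to\widetilde H_{d+1}(X(W\oplus\R)^A;\F)
\]
is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Up to levelwise equivalence, $X$ is built by finitely many cofibre sequences
from suspensions of the spectra $F_{H,V}=\mathbf O(V,-)/H$, where
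$H\subset O(V)$ is closed and $\dim V\leq K$. By the five lemma it suffices to
prove (1) and (2) for these. We use induction on $\dim V$ and the cofibre
sequence
\[
\mathbf O(V,-)\wedge_HS(V)_+\longrightarrow F_{H,V}\longrightarrow
\mathbf O(V,-)\wedge_HS^V=\Sigma^\infty_+\mathbf L(V,-)/H .
\]
As an $A$-spectrum the last term is the suspension spectrum of the
classifying space $B_AH$ of $A$-equivariant principal $H$-bundles
\cite[Section~1.1]{Sch}. It satisfies (1) by the tom Dieck splitting. It
satisfies (2) by the generalized Segal conjecture \cite{MSZ}: for a finite
$p$-group $A$ and a compact Lie group $H$, the map from the fixed points of
$\Sigma^\infty_+B_AH$ to its homotopy fixed points is a $p$-adic equivalence.

The cells of the unit sphere $S(V)$ build the first term from spectra
$F_{H',V}$, where $H'$ fixes a unit vector. Write $V=V'\oplus\R$ accordingly.
Since $H'$ acts faithfully on $V'$, the suspension of $F_{H',V}$ is globally
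equivalent to $F_{H',V'}$ \cite[Theorem~4.1.29]{Sch}. This completes the
induction.

For (3), note that $F_{H,V}(W)^A$ is a wedge over conjugacy classes of
homomorphisms $\phi:A\to H$. The summand of $\phi$ is the Thom space of a
bundle of rank $d-j$ over $\mathbf L(\phi^*V,W)^A/C(\phi)$. Here
$j=\dim V^\phi\leq K$, and the centralizer $C(\phi)$ acts freely. Replacing
$W$ by $W\oplus\R$ induces a $(d-j)$-connected map of these bases. Hence the
cofibre of $\Sigma F_{H,V}(W)^A\to F_{H,V}(W\oplus\R)^A$ has no reduced
homology in degrees at most $2(d-K)+1$. This property passes to $X$, and
$d+2\leq2(d-K)+1$.
\end{proof}

We call a finite free $A$-CW complex $S$ \emph{detecting} if
$h_A^0({\rm pt})\to h_A^0(S)$ is injective.

\begin{cor}\label{detect}
A free $A$-CW complex $E$ for which $h_A^0({\rm pt})\to h_A^0(E)$ is injective
has a detecting subcomplex. In particular $(S^{2k+1})^m$ is detecting for all
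large $k$.
\end{cor}

\begin{proof}
The theory $h_A^*$ takes finite values on finite complexes, and the higher
derived limits of finite groups vanish. So $h_A^0(E)$ is the limit over the
finite subcomplexes of $E$. Now use that $h_A^0({\rm pt})$ is finite.
\end{proof}

\section{The obstruction}

This section contains the proof of Theorem~\ref{obstruction}.

\subsection{Overview of the proof}

We view a collapsed manifold at all scales, and record what is seen near each
point as a cycle of bounded mass. At small scales this cycle is a plane. At
unit scale it is almost zero.

\begin{itemize}
\item In Step 1 we construct these cycles. Their mass, and the dimension of
the space which they span, are bounded in terms of $n$.
\item In Step 2 we keep finitely many of their moments and obtain a finite
spectrum $X$. A collapsed family makes an equivariant homotopy class of $X$
vanish on $S$. By the Segal conjecture the class is then divisible by $p$.
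\item In Step 3 we show that for large $p$ an almost $A$-invariant cycle is
close to a cycle invariant under a torus. The latter has a quotient cycle,
which can be weighted by Legendre symbols.
\item In Step 4 we use the quotient cycles to recover $\lambda(M)$ from the
homotopy class.
\end{itemize}

All constants are chosen before $p$ and depend only on $n$.

\subsection{Step 1: Local models}

Let $\mathcal H$ be the Hilbert space of square integrable half-densities on
$M$. Diffeomorphisms act on it isometrically.

\begin{lemma}\label{embedding}
There is $L=L(n)\geq10$ with the following property. To each metric $g$ and
$r>0$ with $\Ric\geq-(n-1)r^{-2}$ one can assign an $L/r$-Lipschitz map
$f_{g,r}:M\to\mathcal H$ such that $|f_{g,r}(x)-f_{g,r}(x')|\geq30$ whenever
$\dist^g(x,x')\geq4r$. The assignment is continuous and natural under
diffeomorphisms.
\end{lemma}

\begin{proof}
Consider the map sending $x$ to the half-density
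\[
y\longmapsto\min\{1,(2-\dist^g(x,y)/r)_+\}\;\vol(B^g(y,r))^{-1/2}\sqrt{dv^g}.
\]
By the Bishop--Gromov inequality, $r$-balls whose centres are at distance at
most $3r$ have comparable volumes. So the map is $C(n)/r$-Lipschitz and its
values have norm at least $c(n)>0$. Points at distance at least $4r$ have
orthogonal images. Now multiply by a constant.
\end{proof}

We call a map $f:M\to W$ \emph{adapted} to $(g,r)$ if
$\Ric\geq-(n-1)r^{-2}$, if $f$ is $2L/r$-Lipschitz, and if
$|f(x)-f(x')|\geq26$ whenever $\dist^g(x,x')\geq4r$. Translates of $f$ are
then adapted as well. The set $f^{-1}(B(13))$ is contained in the $4r$-ball
about any of its points. Bishop's inequality gives
\begin{equation}\label{mass}
\int_{f^{-1}(B(13))}|\Lambda^ndf|\,dv^g\leq\Lambda
\end{equation}
for a constant $\Lambda=\Lambda(n)$. We take $\Lambda$ larger than the volume
of a Euclidean $n$-ball of radius $12$.

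Suppose that $f(M)$ meets $B(11)$. Let $\nu$ be the probability measure
proportional to $\min\{1,(13-|z|)_+\}\,f_*dv^g$. Let $c$ be its mean and
$\Sigma$ its covariance operator. For a constant $\beta>0$ take a continuous
function $\kappa:\R\to[0,1]$ which is $0$ up to $\beta$ and $1$ from $2\beta$
on, and put
\[
Q=\kappa(\Sigma),\qquad u=(1-Q)c .
\]

\begin{lemma}\label{projection}
For sufficiently small $\beta=\beta(n)$ we have $|(1-Q)z-u|\leq1$ for all
$z\in f(M)$ with $|z|\leq12$. The rank of $Q$ is at most a constant $K=K(n)$.
\end{lemma}

\begin{proof}
Let $z=f(x)$. The preimage of the ball of radius $1/2$ about $z$ contains
$B^g(x,r/4L)$. By Bishop--Gromov this ball has $\nu$-measure at least
$\gamma(n)>0$. If $\langle(1-Q)(z-c),e\rangle>1$ for a unit vector $e$, then
\[
\gamma/4\leq\int\langle(1-Q)(z'-c),e\rangle^2\,d\nu(z')
=\langle\Sigma(1-Q)e,(1-Q)e\rangle\leq2\beta .
\]
This is impossible for $\beta<\gamma/8$. The rank is at most $13^2/\beta$,
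since $\operatorname{tr}\Sigma\leq13^2$.
\end{proof}

The same construction applies to Lebesgue measure on an affine $n$-plane
$V+y$ with $y\perp V$ and $|y|<11$. We take $\beta$ so small that in this case
$Q$ is the orthogonal projection $P_V$. Then $u=y$. We also assume $K\geq n$.

A \emph{model} in $W$ is a triple $(Q,\hat u,T)$ of the following kind.
\begin{itemize}
\item $Q$ is a symmetric operator of rank at most $K$ with $0\leq Q\leq1$, and
$\hat u\in\im Q$.
\item $T$ is a rectifiable $n$-current of mass at most $\Lambda$, supported in
$\im Q\cap\overline{B(12)}$, with no boundary in $B(4)$.
\item $|(1-Q)t-\hat u|\leq1$ for all $t$ in the support of $T$.
\end{itemize}
If $f$ is as above and $|u|\leq5$, then
\begin{equation}\label{modelf}
(Q,\,Qu,\,T_f),\qquad T_f=(Qf)_*[f^{-1}(B(12))],
\end{equation}
is a model. Indeed, for $z\in f(M)$ with $|z|\leq12$ we have
\begin{equation}\label{Qz}
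|Qz|\geq|z|-6,\qquad |(1-Q)Qz-Qu|=|Q((1-Q)z-u)|\leq1 .
\end{equation}

\subsection{Step 2: A finite spectrum}

Fix an integer $J$ and $0<\delta\leq1/30$, to be chosen in Step 4. Let
$\zeta(t)=(1-|t|^2/16)_+$. The \emph{moments} of $T$ are
\[
\tau(T)=\sum_{j=0}^J\int\zeta(t)\,t^{\otimes j}\otimes\vec T(t)\,d\|T\|(t)
\ \in\ \bigoplus_{j=0}^JW^{\otimes j}\otimes\Lambda^nW ,
\]
and the \emph{symbol} of a model is $(Q,\hat u,\tau(T))$. Let $\mathcal P(W)$
be the set of all triples $(Q,Qu,Q_*\tau')$, where $Q$ is as in a model,
$|u|\leq5$, and $\tau'$ is a tensor with $|\tau'|\leq\Lambda\sum_{j\leq J}12^j$.
This set is compact and semialgebraic, and it contains the symbols of the
models \eqref{modelf}.

Among the symbols which lie in $\mathcal P(\R^K)$ choose a finite
$\delta/2$-dense subset. Let $Y\subset\mathcal P(\R^K)$ consist of the points
at distance at most $\delta$ from the $O(K)$-orbits of this subset. Let
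$Y(W)\subset\mathcal P(W)$ consist of the triples which are carried into $Y$
by an isometric embedding $\im Q\to\R^K$. These sets are again compact and
semialgebraic. We define
\begin{align*}
\widetilde X(W)&=\{(Q,\tau,u)\mid |u|\leq5,\ (Q,Qu,\tau)\in Y(W)\},\\
X(W)&=\widetilde X(W)\big/\{\tau=0\text{ or }|u|=5\}.
\end{align*}
The structure map $X(W)\wedge S^U\to X(W\oplus U)$ sends $(Q,\tau,u)\wedge u'$
to $(Q\oplus0,\tau,u+u')$, read as the base point if $|u+u'|\geq5$. This makes
$X$ an orthogonal spectrum.

\begin{lemma}
The spectrum $X$ is finite of level $K$.
\end{lemma}

\begin{proof}
Let $X_j$ be given by $\operatorname{rank}Q\leq j$. Compact invariant
semialgebraic pairs in a representation of a compact Lie group are finite
equivariant CW pairs \cite{PS}. Thus the inclusions are $A$-cofibrations, and
$B_j=(X_j/X_{j-1})(\R^j)$ is a finite $O(j)$-CW complex.

The space $\mathbf O(\R^j,W)\wedge_{O(j)}B_j$ is the one-point compactification
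of a vector bundle with fibre $(\im Q)^\perp$. Split $u=u'+u''$ with
$u'\in\im Q$ and $u''\perp\im Q$. Then $(X_j/X_{j-1})(W)$ is the one-point
compactification of the open disc bundle $|u''|^2<25-|u'|^2$ in that vector
bundle. The collapse maps form a map of spectra. They are equivariant homotopy
equivalences, by radial rescaling of $u''$.
\end{proof}

Now let $M$ be as in Theorem~\ref{obstruction}. Choose an equivariant
embedding $e:M\to W_0$ into a representation, and let $g_0$ be the induced
metric. For $x\in M^A$ let $V_x\subset W_0$ be the oriented tangent plane. It
is orthogonal to $W_0^A$. For $W\supset W_0$ we have the maps
\[
\sigma_x:S^{W^A}\to X(W)^A,\qquad
y\mapsto\big(P_{V_x},\,\tau([V_x\cap B(12)]),\,y\big),
\]
which are compatible with stabilization.

\begin{prop}\label{vanishing}
There is $v=v(n,J,\delta)>0$ such that the following holds. If $S$ is
detecting for $X$ and $M_S$ has a fibrewise $v$-collapsed metric, then
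$\sum_{x\in M^A}[\sigma_x]=0$ in the target of $\Phi$.
\end{prop}

\begin{proof}
An adapted map $f$ has a \emph{scanning map} $S^W\to X(W)$. It sends $y$ to
the triple $(Q,\tau(T_{f+y}),u)$ constructed from $f+y$ if $f(M)+y$ meets
$B(11)$ and $|u|\leq5$, and to the base point otherwise. By \eqref{Qz} the
value is the base point as soon as $f(M)+y$ misses $B(10)$. Uniform convergence
with bounded Lipschitz constants implies weak convergence of the image
currents. So the scanning map depends continuously on $(g,f,y)$. It is natural
under orientation preserving diffeomorphisms of $M$ and linear isometries of
$W$.

Let $(g_s)$ be the collapsed family and put $g_{s,t}=(1-t)g_0+tg_s$. Choose
$r_0<1/4$ so small that $\Ric\geq-(n-1)r_0^{-2}$ for all $g_{s,t}$, and that
$10e/r$ is adapted to $(g_0,r)$ for all $r\leq r_0$. Consider the following
paths of maps into $W_0\oplus\mathcal H$, one after the other, with
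$t\in[0,1]$.
\begin{enumerate}
\item $10e/r_0\oplus tf_{g_0,r_0}$, followed by
$(1-t)10e/r_0\oplus f_{g_0,r_0}$.
\item $0\oplus f_{g_{s,t},r_0}$.
\item $0\oplus f_{g_s,r}$ for $r_0\leq r\leq1/4$.
\end{enumerate}
All their images lie in one compact set. Project $\mathcal H$ onto a
finite-dimensional invariant subspace, moving this set by at most $1$. We get
an equivariant family of adapted maps into a representation $W$. At the
beginning we add the path $10e/r$, $r_1\leq r\leq r_0$, with $r_1$ to be
chosen below.

At the end of (3) the preimage of any ball of radius $12$ lies in a unit ball
of $g_s$. So $|\tau|\leq\delta/2$ everywhere, if $v$ is small. Since $(Q,Qu,0)$
is a model, we can scale $\tau$ linearly to zero inside $\widetilde X(W)$.

Let $\xi\in\pi_0^A(X)$ be the class of the scanning map of $10e/r_1$. We have
constructed an equivariant null-homotopy of its pull-back to $S_+\wedge S^W$.
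As $S$ is detecting, $\xi$ vanishes in $\pi_0^A(X/p)$. Hence $\xi$ is divisible
by $p$, and $\Phi(\xi)=0$.

It remains to compute $\Phi(\xi)$. If $y\in W^A$ and $|10e(x')/r_1+y|<10$,
then $A$ moves $e(x')$ by at most $2r_1$. So $x'$ is at distance $O(r_1)$ from
$M^A$. Thus on $W^A$ the scanning map is constant outside balls of a fixed
radius about the points $-10e(x)/r_1$, $x\in M^A$. After recentring, it
converges on these balls uniformly to $\sigma_x$ as $r_1\to0$. Since $X(W)^A$
is a finite complex, $\Phi(\xi)=\sum_x[\sigma_x]$ for small $r_1$.
\end{proof}

\subsection{Step 3: Quotients of symmetric cycles}

From now on $d=2K+1$ and $W=\R^d\oplus W'$, where $W'$ is any representation
without fixed vectors. Choose one character from each pair $\pm\alpha\neq0$.
Then $W'=\bigoplus W_\alpha$, where $W_\alpha$ is a complex vector space on
which $A$ acts through $\alpha$. The action of $A$ factors through the torus
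$\T_W=\prod_\alpha U(1)$, which acts by scalars on each summand. Define the
$\T_W$-invariant map
\[
\pi:W\to\overline W=\R^d\oplus\bigoplus_\alpha\operatorname{Herm}(W_\alpha),
\qquad\pi(z)=\big(z_0,(z_\alpha z_\alpha^*)_\alpha\big).
\]
Let $\rho:\overline W\to\R^d\times\R^m$ be the linear map which is the identity
on $\R^d$, and whose $i$-th coordinate in $\R^m$ is the sum of the traces of
the components of level $i$. Fix $a=a(n)>0$ such that the box
$I=(-a,a)^d\times(a,2a)^m$ satisfies $(\rho\pi)^{-1}(\overline I)\subset B(1/2)$.
Put $\Gamma=\pi(W)\cap\rho^{-1}(\overline I)$. Let $q:\R^{d+m}\to S^{d+m}$ be a
Lipschitz map of degree one which collapses the complement of $I$ to a point.

A \emph{frame} is a tuple $\ell=(\ell_1,\dots,\ell_m)$ of non-zero complex
linear forms $\ell_i$ on $W_{\alpha_i}$, where $\alpha$ is triangular. Put
$\psi_\ell=\psi(\det\alpha)$. Both $|z|^2$ and $|\ell_i(z)|^2$ are polynomials
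in $\pi(z)$, so the conditions $|z|^2<1$ and $|\ell_i(z)|^2>0$ define an open
set $\Omega_\ell\subset\overline W$. These sets cover $\Gamma$. On
$\pi^{-1}(\Omega_\ell)$ let $\theta_i$ be the argument of $\ell_i$, normalized
to take values in $\R/\Z$. For a rectifiable $n$-cycle $Z$ in $B(1)$ define an
$m$-current on $\Omega_\ell$ by
\[
Z_\ell(\omega)=Z(d\theta_1\wedge\dots\wedge d\theta_m\wedge\pi^*\omega).
\]

\begin{lemma}\label{torus}
Let $Z$ be invariant under a subtorus $\T\subset\T_W$ which contains the image
of $A$. Then each $Z_\ell$ is a rectifiable cycle in $\Omega_\ell$. Let $\ell$,
$\ell'$ be frames, and let $\chi$, $\chi'$ be the tuples of characters by which
$\T$ acts on them. On $\Omega_\ell\cap\Omega_{\ell'}$ the following holds.
\begin{enumerate}
\item If $\chi$ and $\chi'$ have different rational spans, then
$Z_\ell=Z_{\ell'}=0$.
\item If $k\chi'=G\chi$ for an integer $k\geq1$ and an integer matrix $G$, then
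$\det G\neq0$ and $k^mZ_{\ell'}=(\det G)Z_\ell$. If moreover $k$ and $\det G$
are non-zero squares modulo $p$, then
$\psi_{\ell'}Z_{\ell'}=\psi_\ell Z_\ell$ as $\F$-chains.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $\chi:\T\to(\R/\Z)^m$ is a subtorus containing all $p$-torsion
points, because $\alpha$ is a basis of $\widehat A$. So $\chi$ is onto, and
$\T$ permutes the slices of $Z$ by $\theta$ transitively. They all have the
same image under $\pi$. This image is a rectifiable cycle, and it equals the
average of the images, which is $Z_\ell$.

Let $\xi$ be a vector field generating a one-parameter subgroup of $\T$. By
Cartan's formula $\xi\wedge Z$ is a cycle of dimension $n+1$. It is
concentrated on an $n$-rectifiable set, so it vanishes by (C2). Consequently
\begin{equation}\label{tangent}
Z(\omega)=0\quad\text{if $\iota_\xi\omega=0$ and $\xi$ has no zero on
$\operatorname{supp}\omega$},
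\end{equation}
since such a form can be written as $\iota_\xi\omega'$.

In case (1) there is $\xi$ with $d\theta(\xi)=0$ and $d\theta'(\xi)\neq0$. Then
\eqref{tangent} gives $Z_\ell=0$ on the intersection, and $Z_{\ell'}=0$ by
symmetry.

In case (2) the matrix $G$ is non-singular since $\chi'$ is onto. Write
$k\,d\theta'=G\,d\theta+\mu$, where the forms $\mu_i$ vanish on all generating
fields. Expand the product of the forms $k\,d\theta'_i$. A term containing some
$\mu_j$ omits some $d\theta_i$. By \eqref{tangent}, applied to a field with
$d\theta_l(\xi)=\delta_{il}$, it does not contribute. This proves the first
identity. Restricting the characters to $A$ gives
$k^m\det\alpha'=\det G\det\alpha$ in $\F$. The last claim follows, since
$t\psi(t)$ is the Legendre symbol.
\end{proof}

Let $\mathcal Z(W)$ be the set of rectifiable $n$-cycles in $B(1)$ of mass at
most $\Lambda$ which lie in an $A$-invariant subspace of dimension at most
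$K+1$. We call $Z\in\mathcal Z(W)$ \emph{toric} if it is invariant under a torus
as in Lemma~\ref{torus}, and the $\F$-chains $\psi_\ell Z_\ell$ agree on all
overlaps. They then glue to a cycle $\overline Z$ in $\bigcup_\ell\Omega_\ell$,
supported in $\pi(W)$. We put
\[
\cT(Z)=(q\rho)_*(\overline Z\rest\Gamma).
\]
Replacing $\Gamma$ by a compact neighbourhood does not change this chain. Its
boundary is therefore supported in one point, so $\cT(Z)$ is an $m$-cycle in
$S^{d+m}$ with coefficients in $\F$.

For $y\in\R^d$ the plane $(V_x+y)\cap B(1)$ is toric, by Lemma~\ref{torus} with
$\T=\T_W$. If the weights at $x$ are not triangular, some level is missing and
$\overline Z=0$. Otherwise the slices of the plane are orthants. In both cases
\begin{equation}\label{plane}
\cT\big((V_x+y)\cap B(1)\big)=\pm\lambda_x\,q_*\big(\{y\}\times[a,2a]^m\big),
\end{equation}
with a sign depending only on $m$.

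\begin{lemma}\label{approx}
The following statements hold with constants independent of $p$ and $W'$.
\begin{enumerate}
\item For every $\varepsilon>0$ there is $\eta>0$ such that toric cycles with
$\dd(Z,Z')\leq\eta$ satisfy $\mathcal F(\cT(Z)-\cT(Z'))\leq\varepsilon$.
\item For every $\eta>0$ there are $\eta'>0$ and $N$ with the following
property. Suppose that $p\equiv1\bmod8N!$, and that $Z\in\mathcal Z(W)$
satisfies $\dd(bZ,Z)\leq\eta'$ for all $b\in A$. Then $\dd(Z,Z')\leq\eta$ for
some toric cycle $Z'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts we take a sequence of counterexamples, with primes $p_k$ and
groups $A_k$. The cycles lie in invariant subspaces $U_k$ of dimension at most
$2K+2$. After passing to a subsequence we identify all $U_k$ with one space
$U=U_0\oplus U_1\oplus\dots\oplus U_j$. Here $U_0$ is the fixed part, and
$U_1,\dots,U_j$ are the complex isotypic summands. Their characters depend on
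$k$, but their levels do not.

(1) Suppose $\dd(Z_k,Z'_k)\to0$. Fix complex coordinates on the $U_i$. The
finitely many sets $\Omega_\ell$ given by coordinate frames cover
$\Gamma\cap\pi(U)$. On each of them the rectifiable cycles
$E_{k,\ell}=(Z_k)_\ell-(Z'_k)_\ell$ have locally bounded mass and tend weakly
to zero.

The sets $\Gamma\cap\pi(U)$ lie in one compact subset of this union,
independent of $k$. Take a grid in $\overline U$ so fine that each closed cube
$R$ meeting that subset lies in some $\Omega_{\ell(R)}$. By slicing and Fatou's
lemma we can translate the grid and pass to a subsequence so that two things
hold. The walls carry no mass, for each $k$ and in the limit. The currents
$E_{k,\ell(R)}\rest R$ have bounded boundary mass. By (C1) these currents tend
to zero in the flat norm. Since
\[
\cT(Z_k)-\cT(Z'_k)=\sum_R\psi_{\ell(R)}\,(q\rho)_*(E_{k,\ell(R)}\rest R),
\]
the left side tends to zero by (C3).

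(2) Suppose $\eta'_k\to0$ and $N_k\to\infty$. By quadratic reciprocity, every
fixed non-zero integer is a non-zero square modulo $p_k$ for large $k$. By (C1)
we may assume that $Z_k$ converges to a rectifiable cycle $Z$ of mass at most
$\Lambda$.

The group $A_k$ acts on $U$ through $U(1)^j$. After passing to a diagonal
subsequence, each character of $U(1)^j$ is either eventually trivial or
eventually non-trivial on $A_k$. Those of the first kind form a subgroup of
$\Z^j$. Its quotient is torsion-free, because $p_k\to\infty$. So its
annihilator is a torus $\T$, which contains the image of $A_k$ for large $k$.
By Weyl's criterion these images equidistribute in $\T$. Every element of $\T$
is thus a limit of elements of $A_k$, and $Z$ is $\T$-invariant.

Regard $Z$ as a cycle in $U_k$. Only finitely many pairs of tuples
$\chi,\chi'$ of characters of $\T$ occur in $U$. So finitely many integers,
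independent of $k$, occur in Lemma~\ref{torus}\,(2). Hence $Z$ is toric for
large $k$, a contradiction.
\end{proof}

\subsection{Step 4: Recovering the invariant}

Let $w=(Q,\tau,u)\in\widetilde X(W)$. A \emph{representative} of $w$ is a
current
\[
Z=(T+u)\rest B(1),
\]
where $T$ belongs to a model whose symbol is within $\delta$ of $(Q,Qu,\tau)$.
By the definition of $Y$, such a model exists in every $K$-dimensional subspace
containing $\im Q$.

\begin{lemma}\label{reps}
Representatives are cycles in $B(1)$. Given $\eta'>0$, one can choose $J$ and
$\delta$, independently of $W$, such that representatives $Z,Z'$ of $w,w'$
satisfy
\begin{enumerate}
\item $\dd(Z,Z')\leq\eta'$ if $|w-w'|\leq\delta$,
\item $\dd(Z,0)\leq\eta'$ if $|\tau|\leq\delta$ or $|u|\geq5/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be in the support of $T$, and put $s=t+u$ and $o=(1-Q)t-Qu$. Then
$|o|\leq1+13\delta\leq3/2$, and
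\[
t=Qs+o,\qquad u=(1-Q)s-o .
\]
So $|s|<1$ implies $|t|<5/2$ and $|u|<5/2$. Hence $Z$ is a cycle in $B(1)$, and
it is zero if $|u|\geq5/2$.

For a test form $\omega$ as in the definition of $\dd$ we get
$Z(\omega)=T(\phi\,\omega(\cdot+u))$, where $\phi$ is a radial cut-off function
equal to $1$ on $B(5/2)$ and supported in $B(3)$. Restrict the forms
$\zeta^{-1}\phi\,\omega(\cdot+u)$ to $\overline{B(4)}$ in a subspace of
dimension $2K$ containing both models. They are uniformly bounded and uniformly
Lipschitz. By the theorems of Arzel\`a--Ascoli and Weierstrass, they can be
approximated within $\eta'/4\Lambda$ by polynomial forms of degree at most
$J(n,\eta')$ with coefficients bounded in terms of $n$ and $\eta'$. Therefore
\[
|Z(\omega)-Z'(\omega)|\leq\eta'/2+C(n,\eta')\,|\tau(T)-\tau(T')|
+\Lambda|u-u'| .
\]
This gives (1) for small $\delta$. Taking $T'=0$ and $u'=u$ gives (2).
\end{proof}

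\begin{prop}\label{nonvanishing}
There are $J$, $\delta$ and $N$, depending only on $n$, such that the following
holds for $p\equiv1\bmod8N!$. If $\sum_x[\sigma_x]=0$ in
$\widetilde H_d(X(W)^A;\F)$, then $\lambda(M)=0$.
\end{prop}

\begin{proof}
Let $\varepsilon>0$ be small in terms of $d+m$, as required below. Take $\eta$
from Lemma~\ref{approx}\,(1). Apply Lemma~\ref{approx}\,(2) to $\eta/4$ to get
$N$ and $\eta'\leq\eta/4$. Take $J$ and $\delta$ from Lemma~\ref{reps}.

Let $w=(Q,\tau,u)$ be a point of $X(W)^A$ other than the base point. Then
$\im Q$ is invariant and $u\in\R^d$. Since $d\geq K$, we can enlarge $\im Q$ to
an invariant subspace of dimension $K$. So $w$ has a representative
$Z\in\mathcal Z(W)$. For $b\in A$ the cycle $bZ$ also represents $w$, and hence
$\dd(bZ,Z)\leq\eta'$. Choose a toric cycle $Z(w)$ within $\eta/4$ of $Z$. For
$w=\sigma_x(y)$ we take the plane $(V_x+y)\cap B(1)$, which is itself a
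representative. At the base point we take $0$.

By Lemma~\ref{reps}, $X(W)^A$ is covered by open sets on each of which
$\dd(Z(w),Z(w'))\leq\eta$. On such a set the cycles $\cT(Z(w))$ differ by at
most $\varepsilon$ in the flat norm.

Let $z_x$ be the image under $\sigma_x$ of an affine triangulation of
$[-5,5]^d$. By assumption $\sum_xz_x=\partial c$ modulo the base point, for a
singular chain $c$. After subdivision each simplex of $c$ lies in one of our
open sets. To every $j$-simplex $\Delta$ which occurs, $j\leq d$, we now assign
an $(m+j)$-chain $F(\Delta)$ in $S^{d+m}$ with $\partial F=F\partial$.

For a vertex let $F(w)=\cT(Z(w))$. Simplices at the base point are sent to
zero. If $\Delta=\sigma_x\circ\Delta'$ with $\Delta'$ affine, put
\[
F(\Delta)=\pm\lambda_x\,q_*(\Delta'\times[a,2a]^m).
\]
This agrees with \eqref{plane} on vertices. It is well defined, since $\Delta$
determines $\Delta'$ and the oriented plane $V_x$ unless it lies at the base
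point. For $j\geq1$ its mass is at most $\varepsilon$ if the subdivision is
fine. For the remaining simplices we use (C3) and induction on $j\geq1$ to fill
$F(\partial\Delta)$ by a chain of mass at most $C(d+m)\varepsilon$.

For a $(d+1)$-simplex $\Delta$ of $c$, the chain $F(\partial\Delta)$ is a
top-dimensional cycle. For small $\varepsilon$ its mass is less than
$\vol(S^{d+m})$, so it is zero. Thus
\[
0=F(\partial c)=\sum_xF(z_x)=\pm\lambda(M)\,[S^{d+m}].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{obstruction}]
Take $J,\delta,N$ from Proposition~\ref{nonvanishing} and $v$ from
Proposition~\ref{vanishing}. We prove the statement for every detecting complex
$S$, which suffices by Corollary~\ref{detect}.

Suppose that $M_S$ has a fibrewise $v$-collapsed metric. By
Proposition~\ref{vanishing} the class $\sum_x[\sigma_x]$ vanishes at some
representation $\R^{d'}\oplus W'$ with $d'\geq d$ and $(W')^A=0$. By
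Proposition~\ref{finite}\,(3) it already vanishes at $\R^d\oplus W'$. So
$\lambda(M)=0$ by Proposition~\ref{nonvanishing}.
\end{proof}

\section{Bundles with invertible Dirac operator}\label{sec_examples}

Let $p\equiv1\bmod4$. The invariant $\lambda$ is additive under disjoint union
and changes sign with the orientation. It is multiplicative for the action of
$(\Z/p)^{m'}\times(\Z/p)^{m''}$ on a product.

Let $l$ be the least positive quadratic non-residue modulo $p$. Let $C$ be the
compact Riemann surface of $y^p=x(x-1)^{l-1}$, with its action of $\Z/p$. There
are three fixed points, whose weights are the inverses of $1$, $l-1$ and $-l$.
Hence
\begin{equation}\label{curve}
\lambda(C)=1+(l-1)+l=2l\neq0 .
\end{equation}
As $p$ is odd, $C$ has an invariant spin structure and the action lifts to it.

\begin{lemma}\label{examples}
For $m=2,3$ there is a closed simply connected spin $A$-manifold $M^{2m}$ with
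finite fixed set and $\lambda\neq0$, whose equivariant Dirac index vanishes. One
can take $M^4$ to be a connected sum of copies of $S^2\times S^2$.
\end{lemma}

\begin{proof}
Let $m=2$. For $b\in GL_2(\F)$ let $N_b$ be $C\times C$ with the action twisted
so that each weight $\alpha$ becomes $b\alpha$. Its index in
$R(A)=\Z[\widehat A]$ is $b\cdot\operatorname{ind}(N_1)$. Let $\mathcal B$ be
the stabilizer of the line spanned by $(0,1)$. For $b\in\mathcal B$ let $k_b$
be the integer in $(-p/2,p/2)$ congruent to $\psi(\det b)^{-1}$. Put
\[
M'=\bigsqcup_{b\in\mathcal B}k_bN_b ,
\]
where a negative multiplicity reverses the orientation.

Every character is fixed by some $s\in\mathcal B$ with $\det s=-1$, and
$k_{bs}=-k_b$. So $\sum_bk_bb$ annihilates $\Z[\widehat A]$, and
$\operatorname{ind}(M')=0$. The weights of $N_b$ are triangular exactly when $b$
is diagonal, and then $\lambda(N_b)=\psi(\det b)(2l)^2$. Thus
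$\lambda(M')=(p-1)^2(2l)^2\neq0$.

Spin surgeries in the quotient of the free part lift to equivariant spin
surgeries. They change neither $\lambda$ nor the index. First use them to make
$M'$ connected. The non-free set has codimension two, so generators of the
fundamental group can be represented by circles in the free part which embed
disjointly in the quotient. Surgery on these gives a simply connected spin
manifold of signature zero. By Wall's theorem \cite{Wa} it becomes a connected
sum of copies of $S^2\times S^2$ after we add enough such summands along free
orbits.

For $m=3$ make $M^4\times C$ simply connected in the same way.
\end{proof}

The next lemma is a perturbation argument in the tradition of \cite{BG,Ma}. The
role of the $3$-form term in the local formula for the Dirac operator is
discussed in \cite{CDV}.

\begin{lemma}\label{invertible}
Let $A$ act effectively on a closed connected spin manifold of dimension $4$ or
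$6$, with vanishing equivariant index. Then there is an invariant metric with
invertible Dirac operator.
\end{lemma}

\begin{proof}
Choose an invariant metric $g$ for which $\dim\ker D^g$ is minimal, and suppose
that the kernel is non-zero. As the index vanishes, there are non-zero harmonic
spinors $\varphi^\pm$ of opposite chirality which transform by the same
character. By unique continuation both are non-zero at some point $x$ with free
orbit.

There is an orthonormal frame at $x$ with
$\langle e_1e_2e_3\cdot\varphi^+,\varphi^-\rangle\neq0$. In dimension $4$ this
holds because $e_1e_2e_3$ acts on $\Sigma^+$ as $\pm e_4$, and
$T_xM\cdot\varphi^+=\Sigma^-_x$. In dimension $6$ we have
$\Sigma^-\cong(\Sigma^+)^*$, and complex $3$-forms induce all symmetric bilinear
forms on $\Sigma^+$.

Extend the frame to a small ball with disjoint translates, such that the dual
coframe satisfies $\theta^3=dt/|dt|$ for a function $t$. Let $f\not\equiv0$ be a
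real function supported close to $x$. Extend $P=\frac12f^2|dt|\,e_1e_2e_3$
invariantly. Then $(P\varphi^+,\varphi^-)_{L^2}\neq0$, since all translates
contribute equally. If $f$ is scaled to be small, first order perturbation
theory gives $\dim\ker(D^g+P)<\dim\ker D^g$.

Put $\vartheta=\theta^1+i\theta^2$ and $a_k=k^{-1/2}fe^{ikt}$. Define invariant
metrics $g_k$ by replacing $\vartheta$ with $\vartheta+a_k\bar\vartheta$ in the
coframe, on the ball and its translates. Let $\theta^j_k$ and $e_{j,k}$ be the
new coframe and frame. Identify spinors by means of the frames and the square
root of the volume ratio. Then
\[
D^{g_k}=\sum_jc_j\Big(e_{j,k}+\tfrac12\operatorname{div}^ge_{j,k}\Big)
-\tfrac14\,c\Big(\sum_j\theta_k^j\wedge d\theta_k^j\Big),
\]
where $c_j$ are the constant Clifford matrices and $c$ is Clifford
multiplication in the new frame.

Since $e_1(t)=e_2(t)=0$, the coefficients of the first sum converge uniformly to
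those for $g$. The $3$-form differs from that for $g$ by
\[
\operatorname{Re}(\bar a_k\,\vartheta\wedge da_k\wedge\bar\vartheta)+O(k^{-1/2})
=-2f^2\,dt\wedge\theta^1\wedge\theta^2+O(k^{-1/2}).
\]
So $D^{g_k}\to D^g+P$ in the norm of operators $H^1\to L^2$. For large $k$ the
metric $g_k$ has fewer harmonic spinors than $g$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Dirichlet's theorem there is a prime $p$ as in Theorem~\ref{obstruction}. Let
$M$ be an $n$-dimensional product of copies of $M^4$ and at most one copy of
$M^6$. It is simply connected, and $\lambda(M)\neq0$. So (2) holds for $M_S$.
The product of the metrics from Lemma~\ref{invertible} is invariant and has
invertible Dirac operator, which gives (1). Finally, $M^4$ admits positive Ricci
curvature by Sha and Yang \cite{SY}, and $M^6$ admits positive scalar curvature
by \cite{GL,St}.
\end{proof}

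\section{Spaces of metrics}\label{sec_spaces}

\begin{prop}\label{homology}
Let $p$ and $M$ be as in Theorem~\ref{obstruction}, with $\lambda(M)\neq0$. Let
$\cR\subset\cR'$ be $A$-invariant spaces of metrics on $M$. Assume that all
metrics in $\cR$ have $\Ric\geq0$, and that $\cR'$ contains an invariant metric.
Then the inclusion is not an isomorphism on $\F$-homology.
\end{prop}

\begin{proof}
Let $E$ and $E'$ be the products of $EA$ with the realizations of the singular
complexes of $\cR$ and $\cR'$. The invariant metric gives an equivariant section
of $E'\to EA$. So $h_A^0({\rm pt})\to h_A^0(E')$ is injective by
Proposition~\ref{finite}\,(2).

The spectrum $X/p$ is bounded below and its homotopy groups are finite
$p$-groups. Hence an $\F$-homology isomorphism $\cR\to\cR'$ induces an
isomorphism in $X/p$-cohomology, and thus an isomorphism
$h_A^*(E')\to h_A^*(E)$. By Corollary~\ref{detect}, $E$ then has a detecting
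subcomplex $S$. The tautological family gives $M_S$ a fibrewise metric with
$\Ric\geq0$, which is $v$-collapsed after rescaling. The proof of
Theorem~\ref{obstruction} excludes this for every detecting $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spaces}]
Choose $p$ for $n=4k$. We may add to $M^4$ any number of free orbits of summands
$S^2\times S^2$. For (1), apply Proposition~\ref{homology} to the $k$-th power
of the result, with $\cR=\Rric$ and $\cR'=\Rinv$.

For (2), add also one free orbit of summands $\C P^2\#\overline{\C P^2}$. The
result is a connected sum of copies of $\C P^2\#\overline{\C P^2}$, which admits
positive Ricci curvature \cite{SY}. Apply Proposition~\ref{homology} to its
$k$-th power, with $\cR'$ the contractible space of all metrics.
\end{proof}

Curvature entered the proof of Theorem~\ref{obstruction} only through volume
comparison. The recent bound for simplicial volume in terms of scalar curvature
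\cite{OA} suggests that a substitute may exist in that setting. We have not been
able to prove the following statement.

\begin{conjecture}\label{conj}
For suitable $N$ and $k_0$, the bundles in Theorem~\ref{obstruction} have no
fibrewise metric of positive scalar curvature.
\end{conjecture}

\end{document}
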